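# Opers and the local Hamiltonians of quantum Drinfeld–Sokolov models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ODE/IM correspondence for the local Hamiltonians of the quantum Drinfeld–Sokolov model of every untwisted affine Lie algebra, at all levels and all spins, for generic coupling and momentum. To each joint eigenvector of level $N$ we attach a unique oper whose WKB periods are its eigenvalues. This oper has $N$ orbits of additional singularities, counted with multiplicity, all with trivial monodromy. In the non-simply-laced case, Masoero and Raimondo showed that Feigin–Frenkel–Hernandez opers have no excited states. The remedy is to let the spectral parameter multiply the highest long root vector instead of the highest short one.

## 1. Introduction

The ODE/IM correspondence predicts that each state of a quantum Drinfeld–Sokolov model is described by an oper, whose WKB periods are the eigenvalues of the local Hamiltonians [DT, BLZ2, FF2, FH]. For non-simply-laced algebras, Masoero and Raimondo [MR2] found an obstruction: Feigin–Frenkel–Hernandez (FFH) opers admit no additional singularities with trivial monodromy. They left open whether the opers or the quantum theory are incomplete. We identify the appropriate opers and prove the correspondence for the local Hamiltonians.

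Let $\tilde{\mathfrak g}$ be a simply-laced simple Lie algebra, with normalised invariant form $(\cdot|\cdot)$ and Coxeter number $h$. Let $\sigma$ be a diagram automorphism of order $r$, the case $(A_{2n},2)$ excluded, and put $\varepsilon=e^{2\pi i/r}$. The fixed subalgebra $\mathring{\mathfrak g}$ has Cartan subalgebra $\mathfrak h$ and simple roots $\alpha_1,\dots,\alpha_n$. We denote its highest short root by $-\alpha_0$. Every untwisted affine Lie algebra has the form $\mathfrak g'=({}^L\mathring{\mathfrak g})^{(1)}$.

The quantum $\mathfrak g'$-Drinfeld–Sokolov model with coupling $k$ lives in the Heisenberg vertex algebra of $\mathfrak h$ with the form
$$\langle a,b\rangle=(a|b)/rk .$$
Its space $\mathcal I_s$ of *local Hamiltonians of spin* $s\ge1$ consists of the local functionals of weight $s+1$ that commute with the screening operators of momenta $k\alpha_0^\vee,\dots,k\alpha_n^\vee$. It acts on the level $N$ subspace $\mathcal F_\ell[N]$ of the Fock module of momentum $\ell\in\mathfrak h$.

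On the ODE side we consider the connections
$$\mathcal L=z\partial_z+f+\bar\ell+zv+S(z)+\lambda z^k e. \tag{1.1}$$
The ingredients are as follows.

- $f\in\mathring{\mathfrak g}$ is principal nilpotent, and $f+\mathfrak s$ is the Kostant slice of $\tilde{\mathfrak g}$. The element $\bar\ell\in\mathfrak s$ is such that $f+\bar\ell$ is conjugate to $f+\ell$.
- $e\in\mathfrak s$ is a highest root vector. The vector $v\in\mathfrak s$ has weight $-\alpha_0$ and satisfies $\sigma v=\varepsilon v$. If $r=1$ then $v=e$.
- $S$ is a rational $\mathfrak s$-valued function, finite at $\infty$, with $S(0)=0$ and $S(\varepsilon z)=\sigma S(z)$.

FFH connections have $\lambda z^kv$ in place of $\lambda z^ke$.

At a pole $w$ of $S$ with trivial monodromy, $\mathcal L$ has the local form $\partial_z+\sum(z-w)^{\tilde\alpha_i(\nu)}\tilde f_i+(\text{regular Borel part})$, with $\nu\neq0$ dominant in the coroot lattice of $\tilde{\mathfrak g}$ [F]. We call $m_w=(\nu|\nu+2\rho^\vee)/2h\ge1$ the *multiplicity* of $w$. It equals $1$ when $\nu$ is the highest coroot.

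### 1.1. Main result and structure of the paper

The period $\Gamma(\mathcal L)$ along a cycle $\Gamma$ of spin $s$ is defined in §2.3. The basic examples are the coefficients of the large $\lambda$ expansion of the WKB integral from $0$ to $\infty$.

**Theorem 1.1.** *Let $k$ be transcendental.*

1. *There is a linear surjection $\Gamma\mapsto I_\Gamma$ from cycles of spin $s$ onto $\mathcal I_s$. It is determined by requiring that the derivative-free part of $I_\Gamma$ be the part of degree $s+1$ in $\ell$ of the period of (1.1) with $S=0$.*
2. *Fix $N\ge0$ and let $\ell$ lie outside a certain proper algebraic subset of $\mathfrak h$. Then the local Hamiltonians have simple joint spectrum on $\mathcal F_\ell[N]$. For each joint eigenvector there is exactly one connection (1.1) such that every $I_\Gamma$ has eigenvalue $\Gamma(\mathcal L)$.*
3. *This connection has trivial monodromy at every pole of $S$, for all $\lambda$. The poles form $N$ orbits under $z\mapsto\varepsilon z$, counted with multiplicity.*

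By Feigin–Frenkel duality [FF1], the theorem also covers the twisted affine algebras other than $A_{2n}^{(2)}$. We do not prove that every connection with trivial monodromy comes from a state, nor that the multiplicities are generically one. We make no claim about $Q$-operators.

The proof compares the two sides at momentum $\ell=p/\hbar$, to all orders in $\hbar$. This is enough because the statement is algebraic.

*Section 2. Preliminaries.* We fix notation and define periods.

*Section 3. The dispersionless limit.* The leading terms of the periods solve a linear system attached to the root system. The oper has $n$ orbits of double turning points, which give orthogonal coordinates for this system.

*Section 4. Formal Bethe equations.* These equations depend on $n$ partitions and on a *system of actions*. We show how the vacuum solution detects the actions.

*Section 5. Local Hamiltonians.* The quantum model is a generalised $T\bar T$ deformation of $n$ free fermions. Its spectrum therefore solves the Bethe equations for some system of actions.

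*Section 6. Opers.* Darboux transformations at the double turning points give an oper with trivial monodromy for each $n$-tuple of partitions. Its periods solve the Bethe equations for the actions of the oper.

*Section 7. Conclusion.* The two systems of actions agree, because vacuum eigenvalues and vacuum periods are polynomial in $\ell$.

### 1.2. Earlier work

The correspondence originates in [DT, BLZ2]. Its formulation through affine opers is due to [FF2, FH], and [MRV, MR1, MR2] derive the $QQ$-system from opers. Conti and Masoero [CM] discovered the role of Hermite functions at large momentum, which motivates §6.1. Masoero and Ruzza [MRu] treat quantum KdV at the free-fermion point.

In simply-laced types, periods and eigenvalues have been compared at low spin [IZ, KP, IIK]. For $C_2^{(1)}$, Vitchev [V] found by computation a fourth-order operator that reproduces vacuum eigenvalues through spin 15, and made checks at level one. He also observed that the previously proposed linear problems fail. His operator is the case $\tilde{\mathfrak g}=A_3$, $r=2$, $S=0$ of (1.1).

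Several tools are borrowed. The boost and bilocal deformations of Section 5, and their effect on Bethe equations, come from [Z, SZ, BBL, PJT, DDY]; we prove the versions we need. Reflection operators commuting with local Hamiltonians are studied in [KL]. The linear system of Section 3 is a Dunkl system [CHL, FS]. The Weber normal form is that of [AKT].

## 2. Lie algebra preliminaries

### 2.1. Notation

Let $\tilde{\mathfrak h}$ be the Cartan subalgebra of $\tilde{\mathfrak g}$, of dimension $\tilde n$. Let $W,\tilde W$ be the Weyl groups of $\mathring{\mathfrak g},\tilde{\mathfrak g}$. A root $\alpha$ of $\mathring{\mathfrak g}$ is the restriction either of one $\sigma$-fixed root or of $r$ mutually orthogonal roots of $\tilde{\mathfrak g}$. Set $r_\alpha=r$ in the first case and $r_\alpha=1$ in the second.

An element of $\mathfrak s$ of principal degree $d-1$, and the corresponding coordinate, is said to have *weight* $d$. Thus $e$ has weight $h$. Let $h'$ be the weight of $v$. Inspection of the root systems gives
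$$\sum_{\alpha>0}1=\frac{nh}2,\qquad\sum_{\alpha>0}\frac1{r_\alpha}=\frac{nh'}2,\qquad \tilde nh=rnh'. \tag{2.1}$$
Eigenvectors of $\sigma$ in $\mathfrak s$ that are not fixed have weight at most $h'$. Both $f+e$ and $f+v$ are regular semisimple [MR2]. Put
$$\kappa_\alpha=1-k/r_\alpha,\qquad H=h-kh'.$$

We identify $\mathfrak s=\tilde{\mathfrak h}/\tilde W$ and $\mathfrak s^\sigma=\mathfrak h/W$. Let $y:\mathfrak s\to\tilde{\mathfrak h}$ be the multivalued inverse of the quotient map. With $\mu=\lambda z^k$, the operators $z\partial_z$ and $\lambda\partial_\lambda$ become
$$\xi=z\partial_z+k\mu\partial_\mu,\qquad D=\mu\partial_\mu .$$
For $u\in\mathfrak h$ we also write $y=y(\bar u+zv+\mu e)$. If $\mathrm{Eu}$ is the Euler field in $u$, homogeneity reads
$$(\mathrm{Eu}+h'\xi+HD)\,y=y. \tag{2.2}$$

### 2.2. Reflection arrangements

Let $\mathcal M$ be the space of $\tilde W$-equivariant rational maps $\tilde{\mathfrak h}\to\tilde{\mathfrak h}$ with poles only on the mirrors, whose component tangent to each mirror is regular along that mirror. Let $\mathcal M_0$ consist of the polynomial maps, and $\mathcal M_l$ of those with poles of order at most $2l-1$. Through $y$ we regard these maps as functions on $\mathfrak s$. Then $\partial_a\mathcal M_l\subset\mathcal M_{l+1}$ for $a\in\mathfrak s$. We use two published results.

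**(S)** Saito's Hodge decomposition [AT]. The map $\partial_e:\mathcal M_l\to\mathcal M_{l+1}$ is bijective. As $a$ runs over a basis of $\mathfrak s$, the elements $\partial_e^l\partial_ay$ form a basis of $\mathcal M_{l+1}$ over $\mathbb C[\mathfrak s]$, and a basis of $\mathcal M_{l+1}/\mathcal M_l$ over $\mathbb C[\mathfrak s/\mathbb Ce]$.

**(T)** [T, ATW, W]. Let $M_\alpha\ge0$ be $W$-invariant integers. Consider the polynomial maps $F:\mathfrak h\to\mathfrak h$ such that $\alpha^{2M_\alpha}$ divides $\alpha(F)$ for all $\alpha$. They form a free module whose $n$ generators all have degree $\frac2n\sum_{\alpha>0}M_\alpha$.

### 2.3. Periods

Consider $\hbar\xi+L$, where $L=f+t$ and $t=\bar u+zv+S(z)+\mu e$. A rescaling turns it into (1.1) with $\ell=u/\hbar$.

For each branch of $y$, a formal gauge transformation $K$ brings this connection to the form $\hbar\xi+y+O(\hbar)$, with values in $\tilde{\mathfrak h}$. The *resolvent* $R(a)=\mathrm{Ad}_K\,a$, for $a\in\tilde{\mathfrak h}$, is flat and does not depend on the choice of $K$. Define the $\tilde{\mathfrak h}$-valued series $\omega$ by
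$$(\omega|a)=(R(a)|DL)=(R(a)|\mu e).$$
Under a gauge transformation $g$, possibly depending on $\lambda$, flatness of $R$ gives
$$(R|DL)\longmapsto(R|DL)-\hbar\,\xi(R|g^{-1}Dg). \tag{2.3}$$
In particular, modulo the image of $\xi$, the series $\omega$ is $D$ applied to the usual WKB exponent.

**Lemma 2.1.** *We have $\omega=Dy(t)+O(\hbar^2)$. The coefficient of $\hbar^d$ in $\omega/\mu$ is a polynomial in $\xi t,\xi^2t,\dots$ with coefficients in $\mathcal M$, of total weight $1-d-h$.*

*Proof.* The WKB recursion gives homogeneous equivariant rational coefficients. Near a generic point of the mirror of $\tilde\alpha$, the connection can be reduced holomorphically to the Levi subalgebra of $\tilde\alpha$. Hence $R(a)$ is regular there for $a\perp\tilde\alpha$. A Chevalley involution acts by $-1$ on $f+\mathfrak s$ [H, §6], and so on the centraliser of $L$. Applying it shows that odd powers of $\hbar$ are absent. ∎

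Give $z,\mu$ the weights $h',h$. Let $y_0$ be a branch of $y(zv+\mu e)$. Let $\mathcal B$ be the graded ring generated by $z^{\pm1}$, $\mu$ and all $\tilde\alpha(y_0)^{\pm1}$. By Lemma 2.1, $\omega$ has an expansion at infinity $\sum_{s\ge-1}\omega_{(s)}$ with $\omega_{(s)}\in\tilde{\mathfrak h}\otimes\mathcal B_{-s}$. Each term is polynomial in $\hbar$.

**Definition 2.2.** A *cycle of spin* $s\ge1$ is a linear form $\Gamma$ on $\tilde{\mathfrak h}\otimes\mathcal B_{-s}$ that vanishes on the image of $\xi$. We apply it to a function by first taking the component of weight $-s$. The *period* $\Gamma(\mathcal L)$ is $\Gamma(\omega)$ at $\hbar=1$. We put $P_\Gamma(u)=\Gamma(Dy)$.

For example, each component of
$$\int_0^\infty\phi(z,\lambda z^k)\frac{dz}z=\frac hH\lambda^{-s/H}\int_0^\infty\tau^{-ks/H}\phi(\tau,1)\frac{d\tau}\tau \tag{2.4}$$
is a cycle. The right side is taken along a generic ray and regularised at the ends by analytic continuation. The rescaling to $\hbar=1$ divides periods of spin $s$ by $\hbar^{s+1}$.

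## 3. The dispersionless limit

### 3.1. Double turning points

For fixed $u$, let $\mathcal N$ be the $\mathbb C[z]$-span of the functions $\partial_e^l\partial_ay$ on the $(z,\mu)$-plane. No line $z=\text{const}$ lies in the discriminant. So by (S) these functions are linearly independent on each such line. Also by (S), $\mathcal N$ contains the pull-back of every element of $\mathcal M$ of non-positive weight.

If $a$ has weight $d$, we say that $z^m\partial_e^l\partial_ay$ has *order* $l$ and *degree* $mh'+1-d-lh$. It is *invariant* if $\sigma a=\varepsilon^ma$. The operators $\xi$ and $D$ preserve $\mathcal N$, do not raise the degree, and raise the order by at most one. On the graded pieces of the order filtration they induce $\tilde n\times\tilde n$ matrices $\bar\xi,\bar D$ over $\mathbb C[z]$, independent of $l$.

Fix $p\in\mathfrak h$ with algebraically independent coordinates. The line $\bar p+\mathbb Ce$ meets the discriminant of $W$ in $n$ distinct points, which we call *mirror points*. Let $\mathbb D$ be a closed disc in this line containing them and $\bar p$. Until §7.3, $k$ is small and transcendental over $\mathbb Q(p)$.

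**Lemma 3.1.**

1. *For $u$ near $p$, the curves $\lambda=\text{const}$ are simply tangent to the discriminant at $rn$ smooth points. Their $z$-coordinates $\varepsilon^lz_i$, $1\le i\le n$, are distinct and non-zero.*
2. *The map $\bar\xi$ is injective and does not lower degrees. Taking the leading coefficients of the singularities at these points identifies its cokernel with $\mathbb C^{rn}$.*
3. *Let $\theta_i(u)$ be the value of $\log\lambda$ at the $i$-th point. Up to an additive constant it is a non-zero multiple of $\log\varrho_i$, where $\varrho_1,\dots,\varrho_n$ are local holomorphic coordinates on $\mathfrak s^\sigma$ along $\mathbb D$. The discriminant of $W$ is $\prod\varrho_i=0$.*

*Proof.* At $u=0$, homogeneity gives $h'\bar\xi+H\bar D=0$. There $\det\bar D$ is proportional to the discriminant of $f+zv$, a non-zero multiple of $z^{rn}$ by (2.1). The matrix at $u=0$ is the top-degree part of the general one. So for all $u$, the map $\bar\xi$ does not lower degrees and $\det\bar\xi$ has degree $rn$.

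For $\bar u$ near $\mathbb D$, let $\bar u+\mu_ie$ be the points of the discriminant of $W$ on the line through $\bar u$. The $\mu_i$ are local coordinates, the canonical coordinates of [D]. Write $r_i=r_\alpha$ for the corresponding root. Exactly $r/r_i$ branches $\mu=m(z)$ of the discriminant pass through $(0,\mu_i)$. Each is a function of $z^{r_i}$, and $z\mapsto\varepsilon z$ permutes them.

Leading coefficients along these $\tilde n$ branches diagonalise $\bar\xi$, with eigenvalues $km-zm'$. For $k=0$ their product vanishes at $z=0$ to order at least $rn$, hence exactly $rn$. Thus
$$m=\mu_i+c_iz^{r_i}+\cdots,\qquad c_i\neq0. \tag{3.1}$$
For small $k$, the equation $km=zm'$ has a simple root $z^{r_i}=k\mu_i(1+O(k))/r_ic_i$. These roots account for all zeros of $\det\bar\xi$. The functions $z_i^r$ vanish on different divisors, so their values at the generic point $p$ are distinct. Finally, $\lambda=mz^{-k}$ equals $\text{const}\cdot\mu_i^{1-k/r_i}$ times a unit that tends to $1$ with $k$. This proves (3). ∎

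### 3.2. A linear system

Define symmetric endomorphisms of $\mathfrak h$ by
$$C_a(u)=\frac1H\sum_{\alpha>0}\kappa_\alpha\frac{\alpha(a)}{\alpha(u)}\,\alpha^\vee\otimes\alpha .$$
They satisfy $C_ab=C_ba$ and $C_u=1$. By a *solution* we mean a function $P$ such that
$$\operatorname{Hess}P(u)\in\{C_a(u):a\in\mathfrak h\}. \tag{3.2}$$

**Proposition 3.2.** *With derivatives taken in $u$, for $a,b\in\mathfrak h$ we have*
$$\partial_a\partial_by+\sum_{\alpha>0}\frac{\alpha(a)\alpha(b)}{\alpha(u)}\,\partial_{\alpha^\vee}\Big(D+\frac{z\partial_z}{r_\alpha}\Big)y=0. \tag{3.3}$$
*Since $D+z\partial_z/r_\alpha=\kappa_\alpha D+\xi/r_\alpha$, the function $y$ solves (3.2) modulo the image of $\xi$.*

*Proof.* Take the branch with $y=u$ at $z=\mu=0$ and project it to $\mathfrak h$. Let $Y(u)$ be the coefficient of $z^m\mu^l$; it vanishes unless $r\mid m$. It is an equivariant rational map of degree $1-mh'-lh$.

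Put $M_\alpha=l+m/r_\alpha$. Near a generic point of the mirror of $\alpha$, let $\tilde\alpha$ restrict to $\alpha$. Then $\tilde\alpha(y)^2=\alpha(u)^2+O(z^{r_\alpha},\mu)$ is holomorphic. So $\alpha(Y)$ has a pole of order at most $2M_\alpha-1$, and the tangential part of $Y$ is regular and even.

Let $\Xi$ be the corresponding coefficient of the left side of (3.3). Its tangential part is regular. The poles of order $2M_\alpha+1$ in $\alpha(\Xi)$ cancel. Hence $\langle\Xi,F\rangle$ is a polynomial for every generator $F$ in (T). By (2.1) its degree is $-1$, so $\Xi=0$.

For small $z\ne0$, (3.1) shows that the vertical line meets the discriminant in $\tilde n$ distinct points. The monodromy group of $y$ is therefore $\tilde W$, which is irreducible. So (3.3) holds for all components. ∎

Shift $\theta=\log\lambda$, separately for each $i$, so that $\theta_i(p)=0$. Let $\tilde\alpha$ be the root that vanishes at the $i$-th double turning point. Integrating around the two nearby turning points, define
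$$A_i(\theta;u)=-\frac1{4\pi\sqrt{-1}}\oint\tilde\alpha(y)\frac{dz}z. \tag{3.4}$$
This is a solution, and it equals $\theta-\theta_i(u)$ times a unit.

The integral along an open path around one turning point is a non-zero multiple of $A_i\log A_i$ plus a holomorphic function. It solves (3.2) modulo holomorphic functions. Its polar term shows that $\nabla\theta_i\otimes\nabla\theta_i=C_a$ for some $a$. Applying this to $u$ gives $a=H\nabla\theta_i$. From $C_ab=C_ba$ it follows that the $\nabla\theta_i$ are orthogonal.

Thus (3.2) says that the Hessian is diagonal in the coordinates $\varrho_i$:
$$\partial_i\partial_jP=(\partial_j\log\mathsf h_i)\,\partial_iP+(\partial_i\log\mathsf h_j)\,\partial_jP\quad(i\ne j),\qquad \mathsf h_i^{-2}=\langle\nabla\varrho_i,\nabla\varrho_i\rangle. \tag{3.5}$$
At a mirror point $\varrho_1=0$, the function $\mathsf h_1^{-2}/\varrho_1$ and the other $\mathsf h_i$ are units. So (3.5) is holomorphic there. On solutions, every differential operator has a *normal form* $c_0+\sum c_{i,l}\partial_i^l$.

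### 3.3. Polynomial solutions

Let $\mathcal P_s$ be the space of $W$-invariant polynomial solutions of degree $s+1$. Let $m_s$ be the multiplicity of $s\bmod h$ as an exponent of $W$.

**Lemma 3.3.** *The space $\mathcal P_s$ has dimension $m_s$ and consists of the $P_\Gamma$. At $\bar p$ and at each mirror point, finitely many of the derivatives $\partial_i^lP$ can be prescribed arbitrarily for $P\in\mathbb C\oplus\bigoplus\mathcal P_s$.*

*Proof.* An element of $\mathcal P_s$ satisfies $\partial_a\nabla P=sC_a\nabla P$. It is therefore determined by its gradient at a regular eigenvector of a Coxeter element. By invariance, that gradient lies in an eigenspace of dimension $m_s$.

By Proposition 3.2, $P_\Gamma\in\mathcal P_s$. Multiply the cycles (2.4) by $k$ and let $k\to0$. In the limit, the $P_\Gamma$ give the components of the coefficient of $\mu^{-s/h}$ in $y(\bar u+\mu e)$. These span a space of dimension $m_s$: for $s<h$ they are basic invariants, and $\partial_e$ relates $s+h$ to $s$.

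Suppose that at some point of $\mathbb D$ a functional $\sum_{l\geq1} c_{i,l}\partial_{\mu_i}^l$ kills all these limits. Then it kills $y(\bar u+\mu e)$ identically in $\mu$. The singularities $(\mu-\mu_i)^{1/2-l}$ force all $c_{i,l}=0$.

Both assertions are now rank conditions that hold for generic small $k$. They are algebraic over $\overline{\mathbb Q(p)}(k)$, so they hold for our $k$. ∎

Consequently, suppose an operator maps invariant polynomial solutions to invariant polynomials. By Cramer's rule, its normal form is meromorphic along $\mathbb D$ and holomorphic at the mirror points.

## 4. Formal Bethe equations

Let $\mathcal P$ be the space of formal solutions at $p$. A *system of actions* is an $n$-tuple $A_i\in\mathcal P[[\theta]]$ such that $A_i/(\theta-\theta_i(u))$ is a unit. For $F\in\mathbb C[[\theta]]$, equation (3.5) shows that
$$P_{i,F}(u)=\int_0^{\theta_i(u)}F(\theta)\,\partial_\theta A_i(\theta;u)\,d\theta$$
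belongs to $\mathcal P$.

For a partition $Y$, define a linear form on power series in a symbol $\mathsf b$ by
$$[e^{x\mathsf b}]_Y=\hbar x\sum_{j\ge1}e^{\hbar x(Y_j-j+1/2)},$$
where the geometric tail is summed. Thus $[1]_Y=1$ and $[\mathsf b]_Y=0$. For a series $Z(\theta)$ with a simple zero infinitesimally close to $0$, put
$$\Sigma_Y(F;Z)=\Big[\int_0^{Z^{-1}(\mathsf b)}F\,dZ\Big]_Y .$$
This is the Euler–Maclaurin regularisation of the sum of $\hbar F$ over the roots of $Z(\theta)=\hbar(Y_j-j+\frac12)$.

**Definition 4.1.** Let $\mathbf Y=(Y^1,\dots,Y^n)$ be partitions. A continuous linear map $E:\mathcal P\to\mathbb C[[u_0-p,\hbar]]$ *solves the Bethe equations* for $(A,\mathbf Y)$ if $E(P)\equiv P(u_0)\bmod\hbar$, with equality for affine $P$, and
$$E(P_{i,F})=\Sigma_{Y^i}(F;E(A_i))\qquad\text{for all }i,F. \tag{4.1}$$

Replacing $A_i$ by $-A_i$ amounts to transposing $Y^i$.

**Lemma 4.2.** *The solution $E=\sum\hbar^dE_d$ is unique, also when $u_0=p$ is fixed. Each $E_d$ is a differential operator of order at most $d$.*

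*Proof.* Equation (4.1) is automatic for $F=1$, and it does not depend on the lower limit of integration. So we may recentre at $u_0$. Write $A_i=\gamma_i(\theta-\theta_i)+\cdots$. Then $P_{i,\theta^m}=\gamma_i\theta_i^{m+1}/(m+1)+\cdots$. For $m\geq1$, these functions and the affine ones form a topological basis of $\mathcal P$.

For $F=\theta^m$, the right side of (4.1) is $O(\hbar^{m+1})$. It changes by $O(\hbar^{d+1})$ when $E$ changes by $O(\hbar^d)$. Both claims follow. ∎

**Lemma 4.3.** *Let $E,E'$ be the solutions with $\mathbf Y=\emptyset$ for systems $A,A'$, and suppose $A'_i\neq\pm A_i$ for some $i$. Then $E'\neq E$. The first non-zero difference $E'_d-E_d$ has $d$ even and order $o\in\{2,3\}$, with $d\geq4$ if $o=3$. Its principal part has the form*
$$\sum_ic_i(\theta_i)\,\langle\nabla\theta_i,\nabla\theta_i\rangle^{d/2}\,\partial_{\theta_i}^o. \tag{4.2}$$

*Proof.* Suppose an element of $\mathcal P[[\theta]]$ has leading term $\epsilon(u)(\theta-\theta_i)^{j+1}$, with $j\ge0$. The lowest term of (3.5) shows that $\epsilon^2\langle\nabla\theta_i,\nabla\theta_i\rangle$ depends only on $\theta_i$. This applies in particular to the slopes $\gamma_i,\gamma_i'$.

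Recentre at $u_0$. On a solution with lowest term $\theta_i^m$, the value of $E$ is $[(\mathsf b/\gamma_i)^m]_\emptyset+O(\hbar^{m+1})$. Since $[\mathsf b^2]_\emptyset=-\hbar^2/12$, the lemma holds with $d=o=2$ unless all $\gamma_i'=\pm\gamma_i$.

In the remaining case, change signs so that $A'_i-A_i=\epsilon_i(\theta-\theta_i)^{j+1}+\cdots$, with $j\ge1$ and some $\epsilon_i\ne0$. To leading order, $(E'-E)(P'_{i,F})$ equals the defect $\Sigma_\emptyset(F;E(A'_i))-E(P'_{i,F})$. For $F=\theta^m$, integrate both terms by parts and subtract (4.1). The defect becomes
$$-\epsilon_i\Big[\int_{B'}^{B}F'(\theta)(\theta-B')^{j+1}d\theta\Big]+O(\hbar^{m+j+2}),$$
where $B,B'$ are independent copies of $\mathsf b/\gamma_i$.

The moments of $\mathsf b-\mathsf b'$ have generating function $(\hbar x/2)^2/\sinh^2(\hbar x/2)$. Its odd coefficients vanish, and its even coefficients are non-zero multiples of Bernoulli numbers. For $F=\theta$, the bracket is $[(B-B')^{j+2}]/(j+2)$. This gives $d=j+2$ and $o=2$ when $j$ is even.

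When $j$ is odd that bracket vanishes, and $F=\theta^2/2$ gives
$$\frac{j+1}{2(j+2)(j+3)}\,[(B-B')^{j+3}]\neq0.$$
Then $d=j+3$ and $o=3$. In both cases the coefficient of $\partial_{\theta_i}^o$ is a non-zero constant times $\epsilon_i\gamma_i^{-d-1}$, which has the form (4.2). ∎

## 5. Local Hamiltonians and the Bethe equations

### 5.1. Symbols

The Heisenberg algebra $\mathcal V$ is generated by an $\mathfrak h$-valued field $u$ with
$$\langle a,u(t)\rangle\langle b,u(t')\rangle\sim\langle a,b\rangle(t-t')^{-2}.$$
A local functional $\int X\in\mathcal V/\partial\mathcal V$ acts on $\mathcal F_\ell$ as a zero mode on the cylinder, with $\int u=\ell$. Its *symbol* is the polynomial on $\mathfrak h$ obtained by dropping all terms with derivatives.

We use the following results of [FF1], valid for transcendental $k$.

- The local Hamiltonians commute, and $\dim\mathcal I_s=m_s$. As $k\to0$ they tend to the classical Drinfeld–Sokolov Hamiltonians, whose symbols are linearly independent.
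- Let $\beta$ be a screening momentum, $\varphi=\langle\beta,u\rangle/|\beta|$ and $Q_\beta=|\beta|/2-1/|\beta|$. Each local Hamiltonian has a density in the subalgebra generated by $\beta^\perp$ and the Virasoro field $\frac12\varphi^2+Q_\beta\partial\varphi$.

**Proposition 5.1.** *The symbol is an isomorphism $\mathcal I_s\to\mathcal P_s$. Vacuum eigenvalues are $W$-invariant.*

*Proof.* Let $\beta=k\alpha^\vee$ be a screening momentum. For generic $\ell$, the modules $\mathcal F_\ell$ and $\mathcal F_{s_\alpha\ell}$ are isomorphic over the subalgebra just described. The isomorphism intertwines the Hamiltonians, which gives the second claim.

Identify level one with $\mathfrak h$. Since $L_{-1}|\ell\rangle=(\varphi_0+Q_\beta)\varphi_{-1}|\ell\rangle$, the isomorphism acts there by
$$s_\alpha\Big(1+\frac{\kappa_\alpha}{\langle\beta,\ell\rangle}\alpha^\vee\otimes\alpha+O(\ell^{-2})\Big).$$
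Compose these maps along a reduced word for a dominant translation $a$ in the affine Weyl group. The number of walls of direction $\beta$ that are crossed is proportional to $\langle\beta,a\rangle$. So the product is $1+cC_a(\ell)+O(\ell^{-2})$ with $c\neq0$.

A Hamiltonian with symbol $P$ acts on level one by a scalar, plus $\operatorname{Hess}P(\ell)$, plus terms of lower degree. Hence $X=\operatorname{Hess}P(\ell)$ commutes with every $C_a$. Then $Xa=XC_a\ell=C_{X\ell}\,a$, which is (3.2). The symbol map is injective, and the dimensions agree by Lemma 3.3. ∎

We write $I(P)$ for the Hamiltonian with symbol $P$, and put $I_\Gamma=I(P_\Gamma)$. We extend $I$ to affine functions by $I(P)=\int P(u)$.

### 5.2. Free fermions

Let $\varphi_i$ be orthonormal linear coordinates centred at $p$, with $d\varphi_i$ proportional to $d\theta_i(p)$. Rewrite all functionals in the fields $\varphi_i$ and complete with respect to the weight. We let $\sum_w X_w$, with $X_w$ of weight $w$, act as $\sum\hbar^wX_w$ on $\mathcal F_{\pi/\hbar}$. Here $\pi/\hbar$ is a polynomial variable. For an element of $\mathcal I_s$, this is $\hbar^{s+1}$ times its action on $\mathcal F_{u_0/\hbar}$, where $u_0=p+\pi$.

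By the boson–fermion correspondence, a functional without constant term is a sum of *$M$-body kernels*. Such a kernel is a polynomial in the momenta $x_1,\dots,x_M$ of $M$ fields $\psi^*$ and $x'_1,\dots,x'_M$ of $M$ fields $\psi$ of the same species. It is defined on the hyperplane $\sum x_j=\sum x'_j$ and is skew in identical fields.

The one-body functionals are the free charges $Q(F)$, with $F\in\mathcal A=\mathbb C[[x]]^n$. Let $1_i$ be the $i$-th unit vector of $\mathcal A$. The charge $Q(x^m1_i)$ has symbol $\varphi_i^{m+1}/(m+1)$. The bracket with $Q(F)$ multiplies a kernel by
$$\Delta_F=\sum_j\big(F(x_j)-F(x'_j)\big),$$
where each term uses the component of $F$ of the relevant species. The free charges have simple joint spectrum. On the state $\mathbf Y$, the eigenvalue of $Q(F)$ is $\sum_i\Sigma_{Y^i}(F_i;x-\pi_i)$ [BO].

A *hierarchy* is a continuous linear family of commuting functionals $I_F$, $F\in\mathcal A$, such that $I_{1_i}=\int\varphi_i$ and $I_{x^m1_i}=Q(x^m1_i)+\text{higher weights}$. By perturbation theory it has joint eigenvalues $E_F$, labelled by $\mathbf Y$.

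**Lemma 5.2.** *The map $I$ extends continuously to $\mathcal P$. There is a continuous linear map $F\mapsto P_F$ such that $I(P_F)$ is a hierarchy.*

*Proof.* The lowest-weight parts of commuting functionals commute. By Lemma 3.3 there are Hamiltonians whose symbols begin with any given $\varphi_i^m$.

For $m=2$ the lowest part is $\int\varphi_i^2$. So every lowest part is killed by all $\Delta_{x1_i}$ and has no kernels that mix species. For $m=3$ the lowest part is then $\int\varphi_i^3$. So every lowest part is also killed by all $\Delta_{x^21_i}$, and is a constant or a free charge.

Non-zero free charges have non-zero symbols. Thus the lowest weight of $I(P)$ is the order of vanishing of $P$ at $p$. Both claims follow from Lemma 3.3. ∎

### 5.3. Deformations of hierarchies

Choose densities $q_F$ for a hierarchy, and let $\delta_F=(q_F)_{(0)}$. Define currents without constant term by $\delta_Fq_a=\partial j^a_F$. They satisfy $\delta_gj^a_F=\delta_Fj^a_g$. Below, products are normally ordered. For $a,b\in\mathcal A$ and $g\in x\mathcal A$, define
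$$T_gI_F=\int j^g_F,\qquad T_{ab}I_F=\int O_F,\qquad O_F=j^a_F\,q_b-q_a\,j^b_F .$$
We use $T_{ab}$ only when $a$ or $b$ lies in $x\mathcal A$, so that it raises weights. A variation $[K,I_F]$ is called *inner*; it does not change eigenvalues. We write $\langle\!\langle\cdot\rangle\!\rangle$ for the diagonal matrix element in a joint eigenstate.

**Lemma 5.3.** *These variations preserve commutativity. Modulo inner variations, they do not depend on the densities, and $T_{ab}$ commutes with $T_g$. Moreover*
$$T_{ab}E_F=E_b\langle\!\langle j^a_F\rangle\!\rangle-E_a\langle\!\langle j^b_F\rangle\!\rangle. \tag{5.1}$$

*Proof.* The variation $T_g$ is the case where $q_b$ is the vacuum vector. Replacing $q_a$ by $q_a+\partial c$ adds the inner term $\int\delta_F(cq_b)$. Commutativity is preserved because
$$\delta_FO_g-\delta_gO_F=\partial U,\qquad U=j^a_gj^b_F-j^a_Fj^b_g.$$

Let $\Lambda=(q_g)_{(1)}$. Vary the identity $\delta_Fq_g=\partial j^g_F$ and use skew-symmetry. This gives
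$$T_{ab}T_gI_F=\int(\Lambda O_F+U).$$
Under $T_g$, skew-symmetry lets us take $\dot q_a=\Lambda q_a-j^a_g$. The relations $[\partial,\Lambda]=-\delta_g$ and $[\delta_F,\Lambda]=-(j^g_F)_{(0)}$ then give $\dot j^a_F=\Lambda j^a_F$. Wick's formula reads $\Lambda(XY)=(\Lambda X)Y+X\Lambda Y+(\delta_gX)_{(0)}Y$. It yields
$$T_gO_F=\Lambda O_F+U-(\delta_Fj^a_g)_{(0)}q_b .$$
The integral of the last term is $[I_F,[\int j^a_g,I_b]]$, which is inner.

For (5.1) we use Zamolodchikov's argument [Z]. By translation invariance, the derivative of $\langle\!\langle j^a_F(t)q_b(0)-q_a(t)j^b_F(0)\rangle\!\rangle$ is $\langle\!\langle[I_F,q_a(t)q_b(0)]\rangle\!\rangle=0$. So the constant term of this function at $t=0$ equals its zeroth Fourier coefficient. That equality is (5.1). ∎

**Lemma 5.4.** *Up to an inner automorphism and a relabelling of $x\mathcal A$, every hierarchy is obtained from $Q$ by the time-one flow of some $T_\phi=\sum\phi^{ab}T_{ab}$.*

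*Proof.* The flows exist because they raise weights. Suppose the hierarchy agrees with such a flow until the weight exceeds that of $Q$ by $w\ge1$. At that order, the kernels $K_F$ of the difference satisfy $\Delta_gK_F=\Delta_FK_g$.

One-body kernels are removed by relabelling. For $M\ge2$ we have $K_F=\Delta_FK$, where $K$ is rational and its denominator divides every $\Delta_F$. The $\Delta_F$ vanish simultaneously only where $x'$ is a species-preserving permutation of $x$. This locus has codimension $M-1$. So for $M\geq3$ the kernel $K$ is a polynomial, and the variation is inner.

For $M=2$, the kernel $K$ has at most a simple pole on $x_1=x'_1$ and on its image under exchange of identical fields. The residue is a polynomial with $\phi_{ij}(x_1,x_2)=-\phi_{ji}(x_2,x_1)$.

If a free density $q_a$ has kernel $a(x,x')$, then $j^a_F$ has kernel $a(x,x')\frac{F(x)-F(x')}{x-x'}$. Hence the two-body kernel of $T_{ab}Q(F)$ is the antisymmetrisation of
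$$a(x_1,x_1')\,b(x_2,x_2')\,\frac{\Delta_F}{x_1-x'_1}.$$
Its residue is proportional to $a(x_1)b(x_2)-b(x_1)a(x_2)$. So every residue can be removed by changing $\phi$ in degree $w$. Induction on $w$ finishes the proof. ∎

**Theorem 5.5.** *There is a system of actions $A'$ with the following property. For every $\mathbf Y$, the map sending $P$ to the eigenvalue of $I(P)$ on the state $\mathbf Y$ solves the Bethe equations for $(A',\mathbf Y)$.*

*Proof.* Apply Lemma 5.4 to the hierarchy of Lemma 5.2. Let $\vartheta\in x\mathcal A$ have formal parameters as coefficients. Start the same flow from $Q^\vartheta(F)=Q(F\circ(x-\vartheta)^{-1})$. At time zero,
$$E_F=\sum_i\Sigma_{Y^i}(F_i;\,x-\pi_i-\vartheta_i(x)),\qquad F\in x\mathcal A.$$

Let $\partial_a$ be the derivative with respect to $\pi+\vartheta\in\mathcal A$ in the direction $a$. We claim that $\langle\!\langle j^a_F\rangle\!\rangle=\partial_aE_F$ at all times. For $a=1_i$ this holds because $\int j^a_F=\int\partial q_F/\partial\varphi_i$. For $a\in x\mathcal A$, the formula for free currents gives $T_aQ^\vartheta=\partial_aQ^\vartheta$. By Lemma 5.3 the flow preserves this relation modulo inner variations, which proves the claim.

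Now (5.1) reads
$$\partial_tE_F=\sum\phi^{ab}(E_b\,\partial_aE_F-E_a\,\partial_bE_F),\qquad E_{1_i}=\pi_i .$$
Along characteristics, the $E_F$ with $F\in x\mathcal A$ are constant, and $\pi+\vartheta$ obeys linear equations with constant coefficients. So at $t=1$ and $\vartheta=0$ we get
$$E(P_F)=\sum_i\Sigma_{Y^i}(F_i;E(A'_i)).$$
Here $A'_i=x-\varphi_i+\cdots$ lies in $\mathcal P[[x]]$ and does not depend on $\mathbf Y$.

Setting $\hbar=0$ gives $P_F=\sum_i\int_0^{x_i(u)}F_i\,dA_i'$, where $x_i(u)$ is the zero of $A'_i$. These functions have diagonal Hessians, so $\nabla x_i$ is proportional to $\nabla\theta_i$. Thus $x_i$ is a function of $\theta_i$. Changing the variable from $x$ to $\theta$ gives (4.1). ∎

## 6. Opers and the Bethe equations

### 6.1. Opers with trivial monodromy

Let $G$ be the simply connected group of $\tilde{\mathfrak g}$, or $GL_2$ if $\tilde{\mathfrak g}=\mathfrak{sl}_2$. Let $\mathbb K$ be the algebraic closure of $\mathbb C((\hbar))$.

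Fix $i$ and put $x=\log(z/z_i)$. A *background* is an element $V\in\mathfrak s[[x,\hbar]]$ congruent to $\bar p+zv$ modulo $\hbar$. Over $\mathbb C[[x,\theta,\hbar]]$, the connection $\hbar\xi+f+V+\mu e$ reduces to the Levi subalgebra of $\tilde\alpha$. Its $\mathfrak{sl}_2$ part is equivalent to a Schrödinger operator with potential $c_1x^2+c_2\theta+\cdots$, where $c_1c_2\neq0$.

This operator is the pull-back of Weber's equation
$$\hbar^2\psi_{XX}=(X^2/4-Z)\psi \tag{6.1}$$
under some $X=X(x,\theta,\hbar)$ and $Z=Z(\theta,\hbar)$, as in [AKT]. Indeed, one can solve order by order in $(\theta,\hbar)$, because the linearised map $(\delta X,\delta Z)\mapsto\frac12X(X\delta X)'-\delta Z$ is bijective.

For $\nu\in\mathbb Z+\frac12$, let $\lambda_\nu$ be the value of $\lambda$ at which $Z=\hbar\nu$. There (6.1) has a solution equal to a polynomial times $e^{-X^2/4\hbar}$ if $\nu>0$, and times $e^{X^2/4\hbar}$ if $\nu<0$. We call the flat line it spans the *Hermite line*.

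Let $\mathcal O=\mathbb C((x))[[\hbar]]$. The resolvent $R$ is defined over $\mathcal O[[\theta]]$, using the branch $\sqrt{X^2-4Z}=X+\cdots$. The Hermite line is the eigenline of $R(\tilde\alpha^\vee)$ with eigenvalue $\operatorname{sign}\nu$.

Choose a cocharacter $\varpi$ with $\tilde\alpha(\varpi)=1$. For a partition $Y$, put
$$\chi=\prod_{j\geq1}\frac{\lambda-\lambda_{Y_j-j+1/2}}{\lambda-\lambda_{1/2-j}}=1+O(\hbar).$$
After cancellations, its zeros have $\nu>0$ and its poles have $\nu<0$. Order by order in $\hbar$, there is a unique factorisation
$$g=g_+\,\chi^{R(\varpi)} \tag{6.2}$$
in which $g_+\in G(\mathcal O[[\theta]])$, and $g$ is regular in $\lambda$ away from the $\lambda_\nu$ with $g=1+g_1/\lambda+\cdots$ at infinity.

The loop $\chi^{R(\varpi)}$ is a flat automorphism. So the transform of the connection by $g$ has no finite poles in $\lambda$. It therefore equals the original connection plus $z^k[g_1,e]$, a term in the Borel subalgebra. A unipotent gauge transformation independent of $\lambda$ brings it to the form $\hbar\xi+f+V'+\mu e$. We have $V'\in V+\hbar\,\mathfrak s\otimes\mathcal O$, and $V'-V$ modulo $\hbar^{d+1}$ depends only on $V$ modulo $\hbar^d$.

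The key point is that $g$, and hence $V'$, is defined over $\mathbb F=\operatorname{Frac}\mathbb C[[x,\hbar]]$. To see this, note that $\tilde\alpha(\varpi)=1$. So the Hecke modification at $\lambda_\nu$ defined by (6.2) depends only on the Levi reduction and the Hermite line, both of which are defined over $\mathbb F$. The element $g$ is the unique trivialisation of the modified bundle that is normalised at $\infty$, so it descends to $\mathbb F$.

By Weierstrass division, $V'=V'_++V'_-$. Here $V'_+\in\mathfrak s[[x,\hbar]]$, and $V'_-$ is a proper rational function of $z$ whose denominator is a distinguished polynomial in $z-z_i$. These are the regular and polar parts of $V'$ in $\mathcal O$.

**Proposition 6.1.** *For each $\mathbf Y$ there is a function $S_{\mathbf Y}=O(\hbar)$ as in (1.1), rational over $\mathbb K$, with the following properties. Near each $z_i$, the potential $\bar p+zv+S_{\mathbf Y}$ is the transform $V'_i$ of a background $V_i$ by the partition $Y^i$. The corresponding connection has trivial monodromy at every pole of $S_{\mathbf Y}$, for all $\lambda$.*

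*Proof.* Given backgrounds $V_i$, put
$$S(z)=\sum_{i=1}^n\sum_{l=0}^{r-1}\sigma^{-l}\big(V'_{i,-}(\varepsilon^lz)-V'_{i,-}(0)\big).$$
We need $V'_{i,+}=\bar p+zv+S-V'_{i,-}$ near $z_i$. These equations have the form $V_i=\bar p+zv+\hbar\Phi_i(V_1,\dots,V_n)$, where $\Phi_i$ modulo $\hbar^d$ depends only on its arguments modulo $\hbar^d$. So they can be solved by iteration.

At a pole near $z_i$, the connection is gauge equivalent to the regular background for all but finitely many $\lambda$. Trivial monodromy is a polynomial condition in $\lambda$, so it holds for all $\lambda$. The other poles follow by symmetry. ∎

### 6.2. Reduction of the periods

Let $\mathcal N'$ be the localisation of $\mathcal N$ at the polynomials $z^r-z_i^r$.

**Proposition 6.2.** *For the connection of Proposition 6.1, we have $\omega=E(Dy)+\xi\zeta$ with $\zeta\in\mathcal N'[[\hbar]]$. Here $E$ acts in the variable $u$ and has the form*
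$$E(P)=P(p)+\sum_{d\ge1}\hbar^d\sum_{l\ge2}\partial_{a_{d,l}}\Big(\frac{1-\mathrm{Eu}}H\Big)^{l-1}P(p),\qquad a_{d,l}\in\mathfrak h,$$
*with finite inner sums. In particular $\Gamma(\omega)=E(P_\Gamma)$, and $E(P)=P(p)$ for affine $P$.*

*Proof.* Expand $\omega=Dy+\sum\hbar^d\omega_d$, including the dependence of $S_{\mathbf Y}$ on $\hbar$. The components of $S_{\mathbf Y}$ have weight at least $2$ and are bounded at $\infty$. So by Lemma 2.1, $\omega_d$ is an invariant element of $\mathcal N'$ of degree at most $-1$. All primitives below can be taken with the same properties.

*Poles in $z$.* Modulo the image of $\xi$, we can make the poles at $z=\varepsilon^lz_i$ simple. By (2.3), $\omega$ differs near $z_i$ from the density of the background by an $x$-derivative. So the residue at $z_i$ vanishes for $\theta\ne0$. By linear independence on the line $z=z_i$, the simple pole is absent. We are left with an element of $\mathcal N$.

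*Order.* For $a\in\mathfrak h$, the leading coefficient of $D^l\partial_ay$ at the $i$-th double turning point is a non-zero multiple of $\partial_a\theta_i$. By Lemma 3.1, these elements span the invariant part of $\operatorname{coker}\bar\xi$. So we can lower the order to $0$ without raising the degree.

An invariant element $z^m\partial_ay$, $a\in\mathfrak s$, of negative degree has $m=0$. Indeed, either $a$ has weight at most $h'$, or $r\mid m$ and $a$ has weight at most $h\le rh'$. We conclude that
$$\omega_d=\sum_{l\ge0}D^l\partial_{a_{d,l}}y+\xi\zeta_d. \tag{6.3}$$

*The terms $l=0,1$.* Take the branch with $y=p$ at the origin. Evaluating (6.3) there gives $a_{d,0}=0$. On the axis $\mu=0$ we then have $z\partial_z\zeta_d=0$. Since $\zeta_d$ decays at infinity, it vanishes on this axis.

On the axis $z=0$ we have $\xi=kD$, and flatness of $R$ gives $(R|DL)=D(R|L)$. Let $(R|L)_d$ be the coefficient of $\hbar^d$. Then
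$$(R|L)_d-\sum_{l\ge1}D^{l-1}\partial_{a_{d,l}}y-k\zeta_d$$
is constant in $\mu$. It tends to $0$ at infinity, because $(R|L)_1=0$ and $(R|L)_d$ has weight $1-d$. At $\mu=0$ it equals $-a_{d,1}$. So $a_{d,1}=0$. Finally, (2.2) converts (6.3) to the stated form. ∎

For $\mathbf Y=\emptyset$ we have $S=0$, and the reduction is linear algebra at the generic point $\bar p$. It therefore holds with $p$ replaced by a variable $u_0$, with coefficients rational on $\mathfrak s^\sigma$.

### 6.3. The Bethe equations

**Theorem 6.3.** *The functional $E$ of Proposition 6.2 solves the Bethe equations for the actions (3.4), the partitions $\mathbf Y$, and $u_0=p$. For $\mathbf Y=\emptyset$ it does so with variable $u_0$.*

*Proof.* Fix $i$. We attach to each local density its singularity in $\theta$, and compute the singularity of $E(Dy)$ in two ways.

*The singularity map.* Use the Weber coordinates $(X,Z)$ at $\hbar=0$ and $u=p$. Let $\eta=\sqrt{X^2-4Z}$ and $\mathcal U=\eta\,\mathbb C[[X,Z]][\eta^{-2}]$. The quotient $\mathcal U\,dX/d_X\mathcal U$ has a topological basis
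$$Z^j\phi_0\ \ (j\ge0),\qquad\partial_Z^j\phi_0\ \ (j\ge1),\qquad\text{where }\phi_0=-2\,dX/\eta.$$
Moreover $\partial_Z\phi_0=d_X(X/Z\eta)$. So $\mathsf m(\phi_0)=\log Z$ defines a map from this quotient to
$$\big(\mathbb C[[\theta]]\log\theta+\mathbb C((\theta))\big)/\mathbb C[[\theta]]$$
that commutes with $\theta$ and $\partial_\theta$. We apply it to functions by multiplying them by $dx$. It has two properties.

(a) Suppose $\zeta\in\mathcal U[\theta^{-1}]$ and $\xi\zeta\in\mathcal U$. Then $\mathsf m(\xi\zeta)$ is the polar part in $\theta$ of the expansion of $\zeta$ in $\mathbb C((x))((\theta))$. Indeed, $d_X\zeta$ has no residue, so its class is a combination of the $\partial_Z^j\phi_0$ with $j\ge1$. For these the claim follows from the primitive $X/Z\eta$.

(b) The map $\mathsf m$ can be computed in any formal deformation of the coordinates $(X,Z)$. By Taylor's formula, deforming $X$ changes a form by an exact one.

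*First computation.* By the Weber normal form with parameter $u$, we have $\tilde\alpha(y)\,dx=\sqrt{X^2-4A_i}\,dX$. Hence
$$\mathsf m\,\tilde\alpha(E(Dy))=E\big(\partial_\theta A_i\,\log(\theta-\theta_i(u))\big). \tag{6.4}$$

*Second computation.* For Weber's equation, homogeneity shows that the density $(R(\tilde\alpha^\vee)|\partial_ZL)$ has singularity
$$\Psi(Z)=\log Z+\sum_{l\ge1}c_l(\hbar/Z)^l.$$
The raising operator $\hbar\partial_X-X/2$ is a gauge transformation from $Z$ to $Z+\hbar$. It degenerates only at $Z=-\hbar/2$, where its kernel is the Hermite line. By (2.3) and (a),
$$\Psi(Z+\hbar)-\Psi(Z)=\frac{\hbar}{Z+\hbar/2}.$$
The unique solution of the stated form is $\Psi(Z)=[\log(Z-\mathsf b)]_\emptyset$. By (2.3) and (b), the density $\tilde\alpha(\omega^V)$ of the background $V_i$ has singularity $Z'(\theta)\Psi(Z(\theta))$.

By (2.3) and Proposition 6.2, $\tilde\alpha(E(Dy))-\tilde\alpha(\omega^V)=\xi\zeta'$, where
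$$\zeta'=-\hbar(R(\tilde\alpha^\vee)|g^{-1}Dg)-\tilde\alpha(\zeta).$$
This function has no pole along $x=0$, because its derivative has none. By (6.2), its polar part in $\theta$ is that of $-\hbar\,\partial_\theta\log\chi$. So (a) gives
$$\mathsf m\,\tilde\alpha(E(Dy))=Z'\Psi(Z)-\hbar\,\partial_\theta\log\chi=Z'(\theta)\,[\log(Z(\theta)-\mathsf b)]_{Y^i}. \tag{6.5}$$

*Comparison.* The coefficients of $\log\theta$ in (6.4) and (6.5) give $\partial_\theta E(A_i)=Z'$. Multiplying the polar parts by $F$ and taking residues gives
$$E(P_{i,F})=\Sigma_{Y^i}(F;Z).$$
For $F=1$, this says that $E(A_i)$ and $Z$ agree at $\theta=0$. Hence $Z=E(A_i)$, and (4.1) follows. For the vacuum, the same argument applies at every $u_0$ near $p$. ∎

## 7. Proof of the main theorem

In §§7.1–7.2, $E$ is the vacuum functional of the oper and $E'$ that of the quantum model. The operators $E_d$ and $E'_d$ map $\mathcal P_s$ to invariant polynomials of degree $s+1-d$. So their normal forms are holomorphic at the mirror points.

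### 7.1. A computation in rank one

Take a mirror point $\varrho_1=0$. By $W$-invariance we may assume it lies on the mirror of a simple root $\alpha$. Put
$$T=\alpha(u)^2/4,\qquad k_\alpha=k/r_\alpha,\qquad \mathsf x=T/kr_\alpha.$$
Then $\mathsf x=\varphi_1^2/2$, where $\varphi_1$ is the unit normal coordinate.

**Lemma 7.1.** *For $d=2,4$ there is a formal solution $P=\mathsf x^{d/2}\cdot(\text{unit})$ at the mirror point such that $E_dP=E'_dP$ at that point.*

*Proof.* We show that, when the unit has value $1$, both sides equal
$$-\frac1{24}\quad(d=2),\qquad\frac{17-4k_\alpha-4k_\alpha^{-1}}{960}\quad(d=4). \tag{7.1}$$

*The oper.* Near $z=\mu=0$, reduce the vacuum connection $\sigma$-equivariantly to the Levi subalgebra. By (3.1), the block of a root $\tilde\alpha$ restricting to $\alpha$ has potential
$$T+w+\cdots,\qquad w=c_1z^{r_\alpha}+c_2\mu,\quad c_1c_2\ne0.$$
The omitted terms have higher weight, if $T,z^{r_\alpha},\mu$ have weight $2$ and $\hbar$ has weight $1$.

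Define a local cycle as follows. Expand $\tilde\alpha$-components in powers of $T$, keep the terms of weight $1-d$ in $(z,\mu)$, and take the regularised integral along $\lambda=\text{const}$. This operation kills the image of $\xi$ and commutes with derivatives in $u$. On $w^{(1-d)/2}$ it gives a non-zero Beta function.

Applied to $Dy$, it therefore gives a solution $P=T^{d/2}\cdot(\text{unit})$. Applied to $\omega_d$ it gives $E_dP$, by Proposition 6.2. At $T=0$ only the lowest-weight part $T+w$ of the potential contributes. Using $z^{r_\alpha}$ as coordinate reduces the computation to $r_\alpha=1$, with $k$ replaced by $k_\alpha$.

Write $q=T+w$ and use primes for $\xi$. Modulo derivatives, the WKB exponent of $\hbar^2\psi''=q\psi$ is
$$q^{1/2}+\hbar^2\frac{w''}{48q^{3/2}}+\hbar^4\Big(\frac{w''''}{768q^{5/2}}-\frac{7w''^2}{1536q^{7/2}}\Big)+\cdots.$$
With $\varkappa=w'/w$ we have
$$w''/w=(1+k)\varkappa-k,\qquad w''''/w=(1+k+k^2+k^3)\varkappa-(k+k^2+k^3).$$
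Modulo derivatives, $\varkappa w^{-s/2}\equiv0$ and $\varkappa^2w^{-s/2}\equiv-\frac{2k}{s+2}w^{-s/2}$. The normalised periods for $s=1$ and $s=3$ are therefore
$$\mathsf x-\frac{\hbar^2}{24},\qquad \mathsf x^2-\frac{\hbar^2\mathsf x}4+\hbar^4\,\frac{17-4k-4k^{-1}}{960}.$$

*The quantum model.* By Lemma 3.3, approximate $P$ to high order by a polynomial solution. Expand all Hamiltonians at the mirror point. There are symbols beginning with $\varphi_i^2$ for every $i$, and with $\varphi_i^3$ for $i\ge2$. As in Lemma 5.2, it follows that the lowest part of $I(P)$ involves only $\varphi_1$.

That part has weight at most $d$. Its density lies in the Virasoro algebra with central charge $c=13-6(k_\alpha+k_\alpha^{-1})$. So it is the integral of the stress tensor if $d=2$, and of its square if $d=4$. By [BLZ1], the vacuum eigenvalues of these integrals are
$$\Delta-\frac c{24},\qquad\Delta^2-\frac{c+2}{12}\Delta+\frac{c(5c+22)}{2880}.$$
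On the mirror $\Delta=(c-1)/24$, which gives (7.1). ∎

### 7.2. The actions agree

**Proposition 7.2.** *The actions of Theorem 5.5 and those of (3.4) satisfy $A'_i=\pm A_i$ for all $i$.*

*Proof.* Suppose not, and let $\mathcal D=E'_d-E_d$ be as in Lemma 4.3. It lowers degrees by $d$, and $\mathrm{Eu}=H\sum\partial_{\theta_i}$. So the functions $c_i$ in (4.2) are constants. Say $c_1\neq0$, and continue $\mathcal D$ along $\mathbb D$ to the mirror point $\varrho_1=0$.

There $\mathcal D=\sum c_{i,l}\partial_{\varrho_i}^l$ is holomorphic, and (4.2) gives
$$c_{1,o}=\varrho_1^{\,o-d/2}\cdot(\text{unit}).$$
The operator $\mathcal D$ kills the linear function $\alpha(u)=\varrho_1^{1/2}\cdot(\text{unit})$. The most singular term of this identity forces $c_{1,o}$ to vanish on the mirror. Hence $(o,d)$ is $(2,2)$ or $(3,4)$.

In both cases $c_{1,o}$ has a simple zero and $o-1=d/2$. The next term of the same identity forces $c_{1,d/2}\neq0$ at the mirror point. So $\mathcal DP\ne0$ there for every $P=\varrho_1^{d/2}\cdot(\text{unit})$. This contradicts Lemma 7.1. ∎

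### 7.3. End of the proof

Part (1) is Lemma 3.3 together with Proposition 5.1.

*Existence.* Transpose the partitions for which $A'_i=-A_i$. By Theorems 5.5 and 6.3 and Lemma 4.2, the quantum and oper functionals coincide for every $\mathbf Y$. So, over $\mathbb K$ and at $\ell=p/\hbar$, the eigenvalues on the state $\mathbf Y$ are the periods of the connection of Proposition 6.1. The joint spectrum is simple because that of the free charges is.

*The number of poles.* By weight, a period of spin one equals $c\,(f|\bar\ell+S(\infty))+c'$, with $c,c'$ independent of the connection. Also $(f|\bar\ell)=(\ell|\ell)/2$, and the Hamiltonian of spin one has eigenvalue $(\ell|\ell)/2rk+N-n/24$. Comparing with the vacuum gives
$$(f|S(\infty))=rkN.$$

At fixed $z$, the coefficient of $\mu^{-1/h}$ in $\omega$ is a non-zero multiple of $(f|\bar\ell+zv+S)$ plus a constant, again by weight. Expand (2.3) at $\lambda=\infty$ for the gauge $g$ of §6.1. It shows that $z^{-k/h}(f|S)\,dz/z$ has no residue at any pole $w$.

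In the coordinate $\log(z/w)$, the double pole of $(f|S)$ has coefficient $(\nu|\nu+2\rho^\vee)/2=hm_w$. Therefore
$$(f|S)=\sum_wm_w\Big(\frac{hzw}{(z-w)^2}+\frac{kz}{z-w}\Big),$$
and $\sum_w m_w=rN$.

*Generic parameters.* The coordinates of $(k,p/\hbar)$ are algebraically independent. The eigenvectors, the connections, and the identities just proved are defined over the algebraic closure of the field they generate. They therefore exist at every complex point $(k,\ell)$ with algebraically independent coordinates. For fixed transcendental $k$ and fixed $N$, they specialise to a Zariski open set of momenta $\ell$.

*Uniqueness.* Suppose two distinct connections (1.1) have the same $\ell$ and the same periods. Expand the difference of their functions $S$ at infinity. Let $\delta=\sum z^{-m_a}a$ be the part for which $m_ah'+\text{weight}(a)=s+1$ is minimal.

Equality of the periods of spin $s$ says that $D\,\partial_\delta y_0$ lies in the image of $\xi$. On $\mathcal B_{-s}$ we have $h'\xi+HD=-s$. It follows that
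$$\partial_\delta y_0=(s+HD)\zeta\qquad\text{for some }\zeta\in\tilde{\mathfrak h}\otimes\mathcal B_{-s}.$$

Set $z=1$. Then $\zeta$ is algebraic in $\mu$ and regular off the discriminant, which does not contain $\mu=0$. By (S), the left side is the derivative of a locally bounded function. So $\zeta$ is locally bounded on every sheet. The left side decays at infinity, and $s+H\gamma\ne0$ for rational $\gamma$. So $\zeta$ also decays on every sheet. Hence $\zeta=0$ and $\delta=0$, a contradiction. This completes the proof of Theorem 1.1. ∎

**Remark 7.3.** The leading periods of the FFH ground state are coefficients of $y(\bar u+zv)$. By (3.3), they solve (3.2) with $1/r_\alpha$ in place of $\kappa_\alpha$. For $r>1$ this is a different system from the one solved by the symbols of the local Hamiltonians. Thus the obstruction found in [MR2] lies with the opers, and the mismatch is already present in the ground state.
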